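# Sampling from a polytope in Õ(√d) iterations and Õ(md^{3/2}) operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample any exponential distribution on a polytope with $m$ inequalities in $\mathbb R^d$, from a cold start, in $\widetilde O(\sqrt d)$ iterations of amortized cost $\widetilde O(md)$. The best previous bounds were $\widetilde O(d^2)$ and $\widetilde O(m)$ iterations, each of cost $\widetilde O(md^{\omega-1})$. We also estimate the volume in $\widetilde O(md^2/\varepsilon^2)$ operations, and show that the quadratic bound for the Lee–Sidford Dikin walk is sharp.

## 1. Introduction

Let $K=\{x\in\mathbb R^d:Ax\ge b\}$ be bounded and full-dimensional, with $m$ nonzero rows. Let $\pi_\vartheta\propto e^{-\vartheta\cdot x}\mathbf 1_K$.

### Previous results

Lu [1] and Chen–Kook [2] proved that the Lee–Sidford Dikin walk mixes to $\pi_\vartheta$ in $\widetilde O(d^2)$ steps from a $\chi^2$-warm start. For the uniform law, Gu, Shi, Tian and Yang [3] need $\widetilde O(m)$ iterations from a cold start. The table follows [3, Table 1] and omits logarithms. Here $\omega<2.372$ is the matrix multiplication exponent.

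| Method | Iterations | Total operations |
|---|---|---|
| Ball walk with rounding [4] | $d^{7/2}$ | $md^{3.686}$ |
| Dikin walk, cold start [5] | $d^{41/16}$ | $md^{\omega+25/16}$ |
| Dikin walk, warm start [1, 2] | $d^2$ | $md^{\omega+1}$ |
| Idealized Riemannian HMC [6] | $m^{1/3}d^{4/3}$ | not given |
| Proximal sampler, cold start [3] | $m$ | $m^2d^{\omega-1}$ |
| **This paper, cold start** | $\sqrt d$ | $md^{3/2}$ |

### New results

We count exact real operations, including $\exp$, $\log$, and scalar uniform or Gaussian draws.

**Theorem 1.** Suppose we are given $x_0,r,R$ with $B(x_0,r)\subseteq K\subseteq B(x_0,R)$. Let $\kappa=3+R/r+R|\vartheta|$ and $\varepsilon\in(0,1/10)$. There is an algorithm whose output is within total variation distance $\varepsilon$ of $\pi_\vartheta$. It takes $\widetilde O(\sqrt d\log\kappa)$ iterations and
$$\widetilde O(md^{3/2}\log\kappa)$$
operations in expectation. Here $\widetilde O$ hides powers of $\log(m\varepsilon^{-1}\log\kappa)$.

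For $m=O(d)$, the running time falls from about $d^{3.37}$ to $d^{2.5}$. Under the hypothesis of [1], no geometric parameter is needed.

**Corollary 2.** Suppose instead that we are given $\mathsf M$ and one draw from a law $\mu_0$ with $1+\chi^2(\mu_0\|\pi_\vartheta)\le\mathsf M$. Then Theorem 1 holds with $\kappa=m\mathsf M/\varepsilon$, uniformly in $A,b,\vartheta$.

**Corollary 3.** With the input of Theorem 1, one can estimate $\int_Ke^{-\vartheta\cdot x}dx$ within a factor $1\pm\varepsilon$, with probability at least $3/4$, in $\widetilde O(md^2\varepsilon^{-2}\log^2\kappa)$ expected operations.

The algorithm has to change, because the walk in [1] is no faster than quadratic.

**Proposition 4.** Let $g_0$ be the $\ell_p$ Lee–Sidford metric of [1]. For all $d\ge2$ and $p\ge4$, there is a system of $4d-2$ inequalities on which the Metropolis walk with uniform target and proposal $N(x,\varrho^2g_0(x)^{-1}/d)$ has spectral gap $O(p^2\varrho^2/d^2)$.

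Our error is in total variation, as in [3], whereas [1] bounds $\chi^2$. We make no claim about bit complexity and do not optimize logarithms.

### Method and credit

We follow a path of densities $e^{-\theta\cdot x}\prod_i s_i(x)^{w_i}$, where the $s_i$ are the slacks. This is a weighted form of barrier cooling [7]. There are three ingredients.

1. We sample each density with a factorized bouncy particle process [8]. Distant constraints are checked lazily, an idea from [9].
2. We prove that the process forgets its starting point at an accelerated rate. The proof adapts the second-derivative argument for the Wasserstein distance in [10] to jumps and singular walls. Related results for smooth potentials and for billiards are in [11, 12].
3. We steer the weights using samples, through the potential-function game of Lee and Sidford [13]. The Brascamp–Lieb inequality replaces the projection matrix in their analysis.

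## 2. Preliminaries

The letters $C,c$ denote positive universal constants. Put
$$L=C_0\log(m\varepsilon^{-1}\log\kappa),$$
where the large constant $C_0$ is chosen last. A quantity is *negligible* if it is at most $Cm^Ce^{-cL}$. A sum of $(mL\varepsilon^{-1}\log\kappa)^{O(1)}$ negligible terms is below $\varepsilon/10$.

Write $\mathcal N$ for the standard Gaussian law, $\mathcal W$ for the quadratic Wasserstein distance, and $\|u\|_w^2=\sum_iw_iu_i^2$. We use the following known facts.

**(A)** A positive log-concave variable $S$ with mean $\bar S$ satisfies $\mathbb P(S\le u\bar S)\le Cu$ and $\mathbb P(S\ge u\bar S)\le Ce^{-cu}$. This follows from the standard one-dimensional density and tail bounds [14, §5]. Hence $\log(S/\bar S)$ has universal exponential tails.

**(B)** Let $\mu=e^{-U}$ be a probability density on an open convex subset of $\mathbb R^n$, with $\nabla^2U\succ0$. Then $\operatorname{Var}f\le\mathbb E[\nabla f^{\mathsf T}(\nabla^2U)^{-1}\nabla f]$ [15] and $\operatorname{Var}U\le n$ [16]. If $\nabla^2U\succeq kI$, then $\mathcal W^2(\nu,\mu)\le2\,\mathrm{KL}(\nu\|\mu)/k$ [17].

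**(C)** If the $e_i$ are unit vectors, $c_i\ge0$ and $\sum c_ie_ie_i^{\mathsf T}\preceq I$, then $\sum c_i\mathrm{KL}(e_i\cdot V\|\mathcal N)\le\mathrm{KL}(V\|\mathcal N)$ for every random vector $V$ [18].

**(D)** The optimal map $T$ between densities $p$ and $\mu$ with finite second moments is the gradient of a convex function. Its derivative is a positive semidefinite matrix measure. The absolutely continuous part $S$ satisfies $p=\mu(T)\det S$, $p$-almost everywhere (Brenier, McCann; see [17]).

**(E)** Let $E$ be a symmetric $n\times n$ matrix with singular values $\varsigma_1\ge\varsigma_2\ge\cdots$. Randomized subspace iteration uses $O(L/\eta)$ products of $E$ with $n\times k$ matrices. Except with negligible probability, it finds an orthogonal projection $Q$ of rank at most $k$ with $\|(I-Q)E\|\le(1+\eta)\varsigma_{k+1}(E)$ [19, §§9–10].

### The family of densities

Let $P=\{x\in\mathbb R^n:s_i(x)=a_i\cdot x-b_i>0,\ i\le m\}$ be bounded and nonempty. For $w>0$, define
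$$\mu=\mu_{w,\theta}=e^{-U}\ \propto\ e^{-\theta\cdot x}\prod_is_i^{w_i}\,\mathbf 1_P .$$
Put $W=\sum w_i$, $\bar x=\mathbb Ex$, $\bar s_i=\mathbb Es_i$ and $\ell_i=\mathbb E\log s_i$. By (A), $e^{\ell_i}\asymp\bar s_i$.

**Lemma 5.**

(i) $\operatorname{Var}(\sum w_iu_i\log s_i)\le\|u\|_w^2$. For $F\in L^2(\mu)$, the vector $v_i=\operatorname{Cov}(\log s_i,F)$ satisfies $\|v\|_w\le\operatorname{sd}F$ and $\|v\|_\infty\le C\operatorname{sd}F$.

(ii) $\operatorname{sd}(\theta\cdot x)\le\sqrt n+\sqrt W$.

(iii) For Lipschitz $\chi$,
$$\sum_jw_j\bar s_j\,\mathbb E\frac{\chi}{s_j}=\mathbb E\big[(n+W-\theta\cdot(x-\bar x))\chi+\nabla\chi\cdot(x-\bar x)\big].\tag{1}$$
Moreover,
$$|\theta|\le\sum_jw_j|a_j|\,\mathbb E\frac1{s_j}\le(n+W)\max_j\frac{|a_j|}{\bar s_j}.\tag{2}$$

*Proof.* Let $G$ have rows $\sqrt{w_i}\,a_i/s_i$. Then $\nabla^2U=G^{\mathsf T}G$, and the function in (i) has gradient $G^{\mathsf T}(\sqrt w\,u)$. Since $G(G^{\mathsf T}G)^{-1}G^{\mathsf T}\preceq I$, (B) gives the variance bound. Duality and (A) give the bounds on $v$.

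Part (ii) follows from $\theta\cdot x=U+\sum w_i\log s_i+\text{const}$, (B) and (i).

The density vanishes on $\partial P$ and has integrable gradient. Integrating $\operatorname{div}(\chi\mu\,(x-\bar x))$ gives (1). Integrating $\nabla\mu$ gives $\theta=\sum w_ja_j\mathbb E[1/s_j]$. Together with (1) for $\chi=1$, this gives (2). ∎

**Lemma 6.** Let $\mu'=\mu_{w',\theta'}$, with $w'\ge0$ and $\|\sqrt{w'}-\sqrt w\|_2\le L^{-2}$. Suppose that either $\theta'=(1+b)\theta$ with $|b|\le L^{-2}(n+W)^{-1/2}$, or $|\theta'-\theta|\operatorname{diam}P\le1/L$. Write $\mu'=e^F\mu/\mathbb E_\mu e^F$ with $\mathbb E_\mu F=0$. Then $\mathbb E_\mu e^{\pm LF}\le C$.

Consequently $\{|F|>1\}$ has negligible probability under both laws, and $\mu\asymp\mu'$ on its complement.

*Proof.* Put $\Delta=w'-w$. Split $F$ into three centered parts:

- $F_1$ contains the terms $\Delta_i(\log s_i-\ell_i)$ with $|\Delta_i|\le w_i/(6L)$;
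- $F_2$ contains the remaining terms of this form;
- $F_3=-(\theta'-\theta)\cdot(x-\bar x)$.

By Hölder's inequality, it suffices to bound each $\mathbb Ee^{\pm3LF_j}$.

For $|t|\le3L$, tilting by $e^{tF_1}$ leaves all weights at least $w_i/2$. By Lemma 5(i), the second derivative of $\log\mathbb Ee^{tF_1}$ is at most $2\sum\Delta_i^2/w_i\le CL^{-4}$, the sum being over the indices in $F_1$. The same argument with Lemma 5(ii) handles $F_3$ in the first case. In the second case $|F_3|\le1/L$.

Each index in $F_2$ has $|\Delta_i|\le CL(\sqrt{w_i'}-\sqrt{w_i})^2$. These $|\Delta_i|$ sum to at most $CL^{-3}$, so Jensen's inequality and (A) handle $F_2$. ∎

## 3. A sampler that forgets its input

Put $\hat a_i=a_i/|a_i|$. In this section assume that, for a known $\alpha\in[L^{-6}/n,1]$,
$$|a_i|\le C\bar s_i,\qquad \sum_iw_i\frac{a_ia_i^{\mathsf T}}{\bar s_i^2}\succeq c\alpha I,\qquad\sum_iw_i\hat a_i\hat a_i^{\mathsf T}\preceq CI.\tag{H}$$
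Then $w_i\le C$, $W\le Cn$, and all quantities in (2) are $O(n)$. Also $c\alpha|x-\bar x|^2\le\sum w_i(s_i/\bar s_i-1)^2$, so (A) gives
$$\mathbb E|x-\bar x|^4\le C(n/\alpha)^2.\tag{3}$$

**Proposition 7.** Under (H) there is a randomized procedure with the following property. Its run on an input $X\sim\mu$ can be coupled with a point $X^*\sim\mu$ that is *independent of $X$*. Outside an event of negligible probability, the output equals $X^*$. The expected work outside that event is $\widetilde O(mn/\sqrt\alpha)$.

Independence matters because later weights will depend on earlier samples.

### 3.1 The process

Between jumps, let $\dot X=V$ and $\dot V=-\theta$. For each $i$, at rate
$$\lambda_i(x,v)=\frac{w_i\,(a_i\cdot v)_-}{s_i(x)},$$
replace $v$ by its reflection $v-2(\hat a_i\cdot v)\hat a_i$. Here $z_-=\max(-z,0)$.

**Lemma 8.** The process preserves $\mu\otimes\mathcal N$. Started from this law, it stays in $P$ and makes $O(n)$ expected jumps per unit time.

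*Proof.* The integral of $\lambda_i$ is $w_i$ times the total decrease of $\log s_i$. Hence a jump occurs before the boundary is reached. Kill the process if its jumps accumulate.

Fix finitely many jump times and labels in $[0,t]$. The map from the initial state to the final state preserves volume and the energy $\theta\cdot x+|v|^2/2$. The path has weight
$$\mu(x_0)\mathcal N(v_0)\exp\Big(-\int_0^t\sum_i\lambda_i\Big)\prod_{\text{jumps}}\lambda_i .$$
Reverse time and negate velocities. The factors at the jumps are unchanged. Also
$$\sum_i\big[\lambda_i(x,-v)-\lambda_i(x,v)\big]=\frac d{dt}\sum_iw_i\log s_i ,$$
so the change in the exponential cancels the change in the initial density. The two paths have equal weight.

Summing over paths shows that the killed law at time $t$ is at most $\mu\otimes\mathcal N$. By (2), the expected number of jumps up to time $t$ is at most $Cnt$. Killing therefore never occurs, and the law equals $\mu\otimes\mathcal N$. ∎

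### 3.2 An entropy inequality

Define
$$e(x)=\sum_iw_i\big[e^{-L}+(\log(\bar s_i/s_i(x))-L)_+\big].$$
By (A), $\int e\,d\mu$ is negligible.

**Lemma 9.** Let $X_0\sim\nu$, where $d\nu/d\mu$ is bounded, and let $V_0\sim\mathcal N$ be independent of $X_0$. Put $H_t=\mathrm{KL}(X_t\|\mu)$. With $\Gamma=CL$, every $t_*>0$ satisfies
$$\int_0^{t_*}(t_*-t)\big[(\Gamma+1)H_t-\Gamma H_0-\mathbb Ee(X_t)\big]dt\le\tfrac12\mathcal W^2(\nu,\mu).$$

*Proof.* Let $J_t=\mathbb E\,\mathrm{KL}(\operatorname{law}(V_t\mid X_t)\|\mathcal N)$. Data processing and the chain rule give
$$J_t\le H_0-H_t.\tag{4}$$
The generator applied to $v$ is
$$F(x,v)=-\theta+\sum_i\frac{w_ia_i}{s_i(x)}\,2(\hat a_i\cdot v)_-^2 .$$
By Lemma 8, the law of $(X_t,V_t)$ is bounded by a fixed multiple of $\mu\otimes\mathcal N$. Thus the terms of $F$, and all powers of $V_t$, are uniformly integrable in $t$.

*Step 1: smoothing.* Let $Y_t=X_t+\delta Z$, where $Z$ is independent with density proportional to $e^{-\sqrt{1+|z|^2}}$. Let $p_t$ be the density of $Y_t$. Given $Y_t=y$, let $u$ and $\Sigma$ be the mean and covariance of $V_t$, and let $f$ be the mean of $F(X_t,V_t)$. Dynkin's formula gives
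$$\partial_tp+\operatorname{div}(pu)=0,\qquad \partial_tu+(u\cdot\nabla)u=f-p^{-1}\operatorname{div}(p\Sigma).$$

The density $k$ of $\delta Z$ satisfies $|\nabla k|\le k/\delta$. Since $P$ is bounded, $k(y-x)/k(y-x')$ is bounded uniformly over $x,x'\in P$ and all $y$. Hence $u$, its first derivatives, $\Sigma$, $f$ and $p^{-1}\operatorname{div}(p\Sigma)$ are bounded and continuous.

*Step 2: the second derivative.* Put $G(t)=\frac12\mathcal W^2(p_t,\mu)$. Fix $t$, and let $T$ be the optimal map from $p_t$ to $\mu$. Let $\Psi_s$ be the flow of $u$ with $\Psi_t=\mathrm{id}$. Then
$$G(s)\le\tfrac12\int|\Psi_s-T|^2p_t,$$
with equality at $s=t$. These upper supports have uniformly bounded second derivatives on $[0,t_*]$, so $G$ is semiconcave. Also $G'(0+)\le0$, because $u=0$ at time zero.

Differentiate the support twice and integrate by parts. There is no term at infinity, since $T$ is bounded and $p_t$ decays exponentially. By (D), the singular part of the derivative of $T$ contributes a nonpositive term. Thus, for almost every $t$,
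$$G''\le\mathbb E\big[|u|^2+\operatorname{tr}\Sigma-\operatorname{tr}(\Sigma S)\big]+\mathbb E\big[(Y-T(Y))\cdot F(X,V)\big].\tag{5}$$

*Step 3: the first term.* We have $\operatorname{tr}(\Sigma S)\ge n+\log\det\Sigma+\log\det S$. A law with mean $u$ and covariance $\Sigma$ has relative entropy at least $\frac12(|u|^2+\operatorname{tr}\Sigma-n-\log\det\Sigma)$ with respect to $\mathcal N$. By convexity, conditioning on $Y$ instead of $X$ does not increase $J_t$. Using (D), the first term of (5) is therefore at most
$$2J_t+\mathsf h(Y)-\mathbb EU(T(Y)),\tag{6}$$
where $\mathsf h$ is differential entropy.

*Step 4: the second term.* Put
$$\bar T(x)=\mathbb ET(x+\delta Z)\in P,\qquad\rho_i=\frac{s_i(\bar T(X))}{s_i(X)},\qquad\xi_i=\mathbb E[2(\hat a_i\cdot V)_-^2\mid X].$$
Since $Z$ is centered and independent of $(X,V)$, the second term of (5) equals
$$\mathbb E[U(\bar T(X))-U(X)]+\sum_iw_i\,\mathbb E\big[\xi_i(1-\rho_i)+\log\rho_i\big].\tag{7}$$
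Jensen's inequality gives $\mathbb EU(\bar T(X))\le\mathbb EU(T(Y))$.

Let $k_i=\mathrm{KL}(\operatorname{law}(\hat a_i\cdot V\mid X)\|\mathcal N)$. Under $\mathcal N$, the variable $2z_-^2$ has mean one and exponential tails. The variational formula for entropy gives
$$k_i\ge c\min\{|\xi_i-1|,|\xi_i-1|^2\}.$$
Consider the last bracket in (7).

- If $\xi_i\ge1/2$, maximizing over $\rho_i$ bounds it by $\xi_i-1-\log\xi_i\le Ck_i$.
- If $\xi_i<1/2$, then $k_i\ge c$ and the bracket is at most $\frac12+\log\rho_i$.

In both cases it is at most $CLk_i+(\log\rho_i-2L)_+$. By (C) and (H), $\sum w_i\mathbb Ek_i\le CJ_t$. Moreover,
$$(\log\rho_i-2L)_+\le e^{-L}\frac{s_i(\bar T(X))}{\bar s_i}+\Big(\log\frac{\bar s_i}{s_i(X)}-L\Big)_+,$$
and $\mathbb Es_i(\bar T(X))=\bar s_i$. So the sum in (7) is at most $CLJ_t+\mathbb Ee(X_t)$.

*Step 5: conclusion.* Since $H_t=\mathbb EU(X_t)-\mathsf h(X_t)$, equations (4)–(7) give
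$$G''(t)\le\Gamma(H_0-H_t)-H_t+\mathbb Ee(X_t)+\mathsf h(Y_t)-\mathsf h(X_t).$$
Integrate twice, using semiconcavity, $G'(0+)\le0$ and $G(t_*)\ge0$.

Now let $\delta\to0$. The densities of the $X_t$ are uniformly bounded and supported in $P$, so the nonnegative difference $\mathsf h(Y_t)-\mathsf h(X_t)$ is uniformly bounded. It tends to zero by upper semicontinuity of entropy under $\mathcal W$-convergence. Dominated convergence finishes the proof. ∎

### 3.3 Fast simulation

**Lemma 10.** From stationarity, one unit of time can be simulated exactly outside an event of negligible probability. The expected work outside that event is $\widetilde O(mn)$.

*Proof.* We first show that, except with negligible probability,
$$|\hat a_i\cdot V_t|\le L\quad\text{for all }i\text{ and }t\in[0,1].\tag{8}$$
These functions are piecewise linear in $t$. It suffices to check the endpoints and both sides of each jump. By stationarity and (2), the expected number of offending jumps is at most $Cmne^{-L^2/4}$. The simulation below is exact until (8) first fails.

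Process the dyadic subintervals of $[0,1]$ recursively, in time order. The root receives all constraints. At the start of an interval of length $\tau$, evaluate the slacks of the constraints it receives.

- If $s_i\ge2L|a_i|\tau$, then (8) gives $\lambda_i\le w_i/\tau$ throughout the interval. Put Poisson candidate times of that rate in a priority queue. When a candidate is reached, accept it with probability $\lambda_i\tau/w_i$.
- Otherwise pass $i$ to both halves of the interval.

Stop subdividing when no constraint remains or when $\tau\asymp1/(nL^2)$. In a shortest interval, simulate the remaining clocks directly, redrawing them at its start and after every jump. Between jumps $s_i$ is quadratic in time, so its integrated rate can be inverted explicitly. Each evaluation, candidate, redraw or jump costs $\widetilde O(n)$.

By (A) and (H), a given constraint survives a given interval of length $\tau$ with probability at most $CL\tau$. Each of the $O(L)$ levels therefore has $O(mL)$ expected evaluations. Each evaluation creates at most $w_i\le C$ expected candidates.

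It remains to count the redraws after jumps. If clock $i$ is redrawn, then $s_i\le\bar s_i/n$ at that jump. Put $\chi=(2-ns_i/\bar s_i)_+$. By stationarity and (H), the expected number of such jumps is at most $C\sum_jw_j\bar s_j\mathbb E[\chi/s_j]$.

We have $\mathbb P(\chi>0)\le C/n$ and $\nabla\chi\cdot(x-\bar x)\le n\mathbf 1_{\chi>0}$. Hence (1) and Lemma 5(ii) bound this expectation by
$$C\big(n\cdot n^{-1}+\sqrt n\cdot n^{-1/2}+n\cdot n^{-1}\big)\le C.$$
There are thus $O(m)$ expected redraws after jumps. ∎

### 3.4 Proof of Proposition 7

Let $t_*=CL/\sqrt\alpha$. A *round* draws a fresh Gaussian velocity and runs the process for an independent time with density $2(t_*-t)/t_*^2$ on $[0,t_*]$.

Given $X$, set $\zeta=X+e^{-L}Z$ and $X'=\zeta+e^{-L}Z'$, with independent standard Gaussians $Z,Z'$. Run $CL^2$ rounds from $X'$.

By (2), $\|\nabla\mu\|_{L^1}\le Cn$. Comparing joint densities shows that $(\zeta,X')$ and $(\zeta,X)$ are within total variation $Cn^{3/2}e^{-L}$. We may therefore analyze the rounds as if they started from $X$, conditionally on $\zeta$. Lemma 10 then gives the cost.

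Let $\nu_k^\zeta$ be the conditional law after $k$ rounds, and let $I_k=\mathbb E_\zeta\mathrm{KL}(\nu_k^\zeta\|\mu)$. Each $\nu_k^\zeta$ has bounded density with respect to $\mu$, and $\mathbb E_\zeta\nu_k^\zeta=\mu$. The Gaussian channel bound and (3) give $I_0\le CnL$.

Let $P_L=\{x\in P:s_i\le L\bar s_i\ \forall i\}$ and $\mu_L=\mu(\cdot\mid P_L)$. On $P_L$ we have $\nabla^2U\succeq c\alpha L^{-2}I$. Split any law $\nu$ into its parts inside and outside $P_L$. Then (B) and the chain rule give
$$\mathcal W^2(\nu,\mu_L)\le\frac{CL^2}\alpha\mathrm{KL}(\nu\|\mu)+\iint_{x\notin P_L}|x-x'|^2\,\nu(dx)\,\mu_L(dx').$$
The last term is linear in $\nu$. By (A) and (3), it is negligible for $\nu=\mu$. Apply the inequality to $\nu_k^\zeta$ and to $\mu$, and use the triangle inequality:
$$\mathbb E_\zeta\mathcal W^2(\nu_k^\zeta,\mu)\le CL^2\alpha^{-1}I_k+\text{negligible}.$$

Take the constant in $t_*$ large. Lemma 9 and convexity of relative entropy yield
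$$(\Gamma+1)I_{k+1}\le(\Gamma+\tfrac12)I_k+\text{negligible}.$$
After $CL^2$ rounds, $I_k$ is negligible. By Pinsker's inequality, the output law given $\zeta$ is negligibly far from $\mu$ on average. The actual procedure depends on $X$ only through $\zeta$, so the same holds given $X$. A maximal coupling completes the proof. ∎

## 4. Steering the weights

Fix
$$\gamma=L^{-1},\qquad\eta=L^{-5},\qquad h=L^{-9}n^{-1/2}.$$
A *state* is a triple $(g,\alpha,\theta)$ with $g\in\mathbb R^m_{>0}$ and $0<\alpha\le1$. Its law is $\mu_{w,\theta}$ with $w=\alpha g$. Define
$$D_i=g_i^{1/2-\gamma}e^{-\ell_i},\qquad M=\sum_iD_i^2a_ia_i^{\mathsf T},\qquad\sigma_i=D_i^2a_i^{\mathsf T}M^{-1}a_i,\qquad z_i=\log\frac{\sigma_i}{g_i}.$$
The equation $z=0$ says that $g$ is the vector of $\ell_L$ Lewis weights at the slacks $e^{\ell_i}$.

Call the state *balanced* if $\|z\|_\infty\le2L^{-2}$. Since $\sigma_i\le1$ and $\sum\sigma_i=n$, balance implies $g_i\le2$ and $\sum g_i\le2n$. A *frame* is a matrix $B$ with $\frac12I\preceq B^{\mathsf T}MB\preceq2I$.

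**Lemma 11.** In the coordinates $x=By$ of any frame, a balanced state satisfies (H).

*Proof.* In these coordinates $|a_i|^2/\bar s_i^2\asymp\sigma_i/g_i^{1-2\gamma}\asymp g_i^{2\gamma}\le C$.

Indices with $g_i<1/(8m)$ have total weight at most $1/8$ and total leverage at most $1/4$. They therefore contribute at most $M/4$ to $M$. Every other index has $g_i^{2\gamma}\asymp1$. For those indices, the matrices $D_i^2a_ia_i^{\mathsf T}$, $g_ia_ia_i^{\mathsf T}/\bar s_i^2$ and $g_i\hat a_i\hat a_i^{\mathsf T}$ agree up to constant factors. Both matrix inequalities follow. ∎

A *move* is one of the following:

- at $\alpha=1$, replace $\theta$ by $e^{\pm h}\theta$;
- at $\alpha=1$, replace $\theta$ by $\theta'$ with $|\theta'-\theta|\operatorname{diam}P\le2h$;
- replace $\alpha$ by $e^{-h}\alpha$.

A *step* makes one move and also corrects $g$, using an estimate $\tilde z$ with $\|\tilde z-z\|_\infty\le\eta$. Put $q_i=\sinh(L^3\tilde z_i)$. Let $u$ maximize $q\cdot u$ over
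$$\mathcal U=\{u:\|u\|_\infty\le1,\ \|u\|_g\le L^{-2}\},$$
and replace $g_i$ by $g_ie^{\eta u_i}$. The maximizer is a clipped multiple of $(q_i/g_i)_i$ and is found by sorting.

**Lemma 12.** Let $\Phi=\sum_i\cosh(L^3z_i)$. The condition $\Phi\le e^L/2$ implies balance and is preserved by every step. If $\log g$, $\log\alpha$ and $\theta$ are interpolated linearly over $t\in[0,1]$, then
$$\|\dot\ell\|_\infty+\Big\|\frac d{dt}\sqrt w\Big\|_2\le C\sqrt\alpha\,L^{-7},\qquad\|M^{-1/2}\dot MM^{-1/2}\|_F\le\eta.\tag{9}$$

*Proof.* The condition gives $\|z\|_\infty\le L^{-2}$ at $t=0$. We show below that $\|\dot z\|_\infty\le C\eta$ as long as balance holds, so balance holds throughout the step. The norms weighted by $\sigma$, by the current $g$ and by the initial $g$ then agree within a factor $1+CL^{-2}$.

*The derivative.* Let $\mathsf P$ be the orthogonal projection onto the column space of $\operatorname{Diag}(D)A$. Define
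$$\Pi_{ij}=\mathsf P_{ij}^2/\sigma_i,\qquad\mathcal C_{ij}=\operatorname{Cov}(\log s_i,\log s_j)\,w_j .$$
The matrix $\Pi$ is stochastic, and it is self-adjoint and positive semidefinite on $\ell_2(\sigma)$. Since $\mathsf P_{ij}^2\le\sigma_i\sigma_j$, Jensen's inequality gives $\|\Pi v\|_\infty\le\|v\|_\sigma$. By Lemma 5(i), $\mathcal C$ is self-adjoint on $\ell_2(w)$, with $0\preceq\mathcal C\preceq I$ and $\|\mathcal Cv\|_\infty\le C\|v\|_w$.

By Lemma 5, the move contributes to $\partial_t\log\mu$ a function of standard deviation at most $C\sqrt\alpha L^{-9}$. Therefore
$$\dot\ell=\eta\,\mathcal Cu+f,\qquad\|f\|_g\le CL^{-9},\qquad\|f\|_\infty\le C\sqrt\alpha L^{-9}.$$
Put $v=\frac d{dt}\log D=(\frac12-\gamma)\eta u-\dot\ell$. Differentiation gives
$$\frac d{dt}\log\sigma=2(I-\Pi)v,\qquad\|M^{-1/2}\dot MM^{-1/2}\|_F^2=4\langle v,\Pi v\rangle_\sigma .$$
We have $\|v\|_\sigma\le CL^{-7}$ and $\|\frac d{dt}\sqrt w\|_2\le\eta\|u\|_w+h\sqrt W$. These formulas prove (9). They also give
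$$\dot z=-\eta\mathcal Ju-2(I-\Pi)f,$$
where
$$\mathcal J=I-(I-\Pi)(I-2\mathcal C)+2\gamma(I-\Pi)=2\gamma I+(1-2\gamma)\Pi+2(I-\Pi)\mathcal C .$$
In particular, $\mathcal Ju\in C\,\mathcal U$ and $2(I-\Pi)f\in CL^{-2}\eta\,\mathcal U$. Hence $\dot z\in C\eta\,\mathcal U$.

*The correction makes progress.* Suppose $\|y\|_\sigma=1$, and set $b=\langle y,(I-\Pi)y\rangle_\sigma\in[0,1]$. Then $\|(I-\Pi)y\|_\sigma\le\sqrt b$ and $\|(I-2\mathcal C)y\|_\sigma\le1+CL^{-2}$. The first formula for $\mathcal J$ gives
$$\langle y,\mathcal Jy\rangle_\sigma\ge1-\sqrt b+2\gamma b-CL^{-2}\ge2\gamma-CL^{-2}.$$
Changing the weights from $\sigma$ to $g$ costs another $CL^{-2}$, so $\langle u,\mathcal Ju\rangle_g\ge\gamma\|u\|_g^2$. The second formula gives $\|\mathcal Ju-2\gamma u\|_\infty\le CL^{-2}\le\gamma$.

The optimality conditions for $u$ read $q_i=\tau g_iu_i+q_i'$, with $\tau\ge0$ and $q_i'u_i=|q_i'|$. Write $\|q\|_*=\max_{y\in\mathcal U}q\cdot y$. Then
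$$q\cdot\mathcal Ju\ge\gamma\tau\|u\|_g^2+\gamma\|q'\|_1=\gamma\|q\|_* .$$

*The potential.* During the step $\|z-\tilde z\|_\infty\le C\eta$, so $|\sinh(L^3z_i)-q_i|\le CL^{-2}(|q_i|+1)$. The set $\mathcal U$ is invariant under coordinate sign changes. Therefore
$$\frac{\dot\Phi}{L^3\eta}\le-L^{-1}\|q\|_*+CL^{-2}(\|q\|_*+m).$$
If initially $\Phi\ge e^L/4$, then $\|q\|_*\ge L^{-2}\|q\|_1/\sqrt{2n}\ge m$, and $\Phi$ decreases. Otherwise $\Phi$ grows by a factor at most $e^{CL^{-2}}\le2$. ∎

## 5. Maintaining a frame

Square matrices of order $k$ can be multiplied and factored in $O(k^{5/2})$ operations [20]. By blocking, an $m\times n$ matrix and an $n\times k$ matrix, $k\le n$, can be multiplied in $O(mn\sqrt k)$ operations. We batch low-rank updates, in the spirit of [21].

**Lemma 13.** Suppose that before each step we know $\tilde\ell$ with $\|\tilde\ell-\ell\|_\infty\le\eta/10$. Then we can maintain a frame $B$ and the product $AB$, and compute $\tilde z$. The cost is $O(mn^{3/2})$ initially and $\widetilde O(mn)$ amortized per step. The failure probability per step is negligible. The frame computed before a step is still a frame after it.

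*Proof.* Define $\tilde D$ and $\tilde M$ using $\tilde\ell$. Put $E=B^{\mathsf T}MB-I$ and $\tilde E=B^{\mathsf T}\tilde MB-I$. We keep $\|E\|\le\sqrt\eta$, which implies $\|E-\tilde E\|\le C\eta$. We apply $\tilde E$ through $AB$, without forming it. By (9), a step changes $E$ by at most $C\eta$ in Frobenius norm.

Let $J=\lceil\log_4n\rceil$. The *level* of a step is the largest $j\le J$ such that $2^j$ divides its index. At level $J$, factor $\tilde M$ afresh. This gives $\|E\|\le C\eta$.

At level $j<J$, apply (E) to $\tilde E$ with $k=4^j$, and set
$$\Delta=\tilde E-(I-Q)\tilde E(I-Q),\qquad B\leftarrow B(I-\Delta/2).$$
The matrix $\Delta$ has rank at most $2k$. The update costs $\widetilde O(mn2^j)$ and occurs at most once every $2^j$ steps. This gives the stated amortized cost.

Expanding the product and using $\|E\|\le\sqrt\eta$ gives
$$E_{\rm new}=(I-Q)E(I-Q)+N,\qquad\operatorname{rank}N\le Ck,\qquad\|N\|\le C\eta .$$
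By (E), $\|E_{\rm new}\|\le\varsigma_{k+1}(E)+C\eta$.

Let $\phi_\tau(E)$ be the Frobenius distance from $E$ to the operator-norm ball of radius $\tau$. Compression by $I-Q$ does not increase $\phi_\tau$. A level-$j$ update therefore increases it by at most $C\eta2^j$. Also $\varsigma_{k+1}(E)\le\tau+\phi_\tau(E)/\sqrt k$.

We claim that after a level-$j$ update,
$$\|E\|\le\tau_j:=C'(J+1)(J+1-j)\eta .$$
This holds for $j=J$. For $j<J$, the update $2^j$ steps earlier had a higher level. By induction on time, it left $\phi_{\tau_{j+1}}=0$. Since then, $\phi_{\tau_{j+1}}$ has grown by at most
$$C\eta2^j+\sum_{i<j}2^{j-i}\,C\eta2^i\le C(J+1)\eta2^j .$$
Hence $\varsigma_{4^j+1}(E)\le\tau_{j+1}+C(J+1)\eta$, which proves the claim for large $C'$. Since $\tau_0+C\eta\le CL^{-3}\le\sqrt\eta$, the invariant is preserved.

Finally, the numbers $\tilde D_i^2|(I+\tilde E)^{-1/2}B^{\mathsf T}a_i|^2$ are within $e^{\pm2\eta/5}$ of $\sigma_i$. We estimate them all within $e^{\pm\eta/2}$ by a Gaussian sketch with $O(L/\eta^2)$ vectors. The inverse square root is applied by its power series. This costs $\widetilde O(mn)$ and gives $\tilde z$. ∎

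## 6. Proof of Theorem 1

### Initialization

Translate so that $x_0=0$. Following the pencil construction of [22], let $n=d+1$ and
$$P=\Big\{(x,t):x\in\operatorname{int}K,\ \ t+x_j>0\ (j\le d),\ \ t-\sum_jx_j>0,\ \ t<2dR\Big\}.$$
There are $O(m)$ constraints, and we keep writing $m$ for their number. We have $\operatorname{diam}P\le4dR$. Every slice lies in $K$, and the slices with $t>dR$ equal $\operatorname{int}K$. Under the law $\pi^P\propto e^{-\vartheta\cdot x}\mathbf 1_P$, the event $t>dR$ thus has probability at least $1/2$. Conditionally on this event, $x\sim\pi_\vartheta$.

List the $n$ homogeneous constraints first. Their slacks are linear coordinates, and the inverse coordinate map has norm $O(1)$. Every other constraint has $s_i(0)\ge r|a_i|$.

Put $\beta=e^{2L}/r$, $\alpha=1$ and $\theta=\beta\sum_{i\le n}a_i$. Let $\mu^0$ be the law under which the first $n$ slacks are independent with density $\beta^2se^{-\beta s}$. Set
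$$\ell_i^0=\mathbb E_{\mu^0}\log s_i\ \ (i\le n),\qquad\ell_i^0=\log s_i(0)\ \ (i>n),\qquad M^0=\sum_{i\le n}e^{-2\ell_i^0}a_ia_i^{\mathsf T}.$$
Choose $g_i=1$ for $i\le n$. For $i>n$, choose $g_i$ by
$$g_i^{2\gamma}=a_i^{\mathsf T}(M^0)^{-1}a_i/s_i(0)^2\le Ce^{-4L}.$$

The initial law is proportional to $\varphi\mu^0$, where $\varphi=\prod_{i>n}(s_i/s_i(0))_+^{g_i}$. We have $|\varphi-1|\le|(x,t)|/r$, and this bound has negligible $\mu^0$-mean. So the initial law is negligibly far from $\mu^0$ in total variation.

For $i>n$, it follows that $|\log s_i-\ell_i^0|$ is negligible except with negligible probability. All log-slacks have bounded variance by (A). Cauchy–Schwarz now shows that $\|\ell-\ell^0\|_\infty$ is negligible.

With $\ell^0$ in place of $\ell$, we have $D_i^2a_i^{\mathsf T}(M^0)^{-1}a_i=g_i$ for every $i$, and $M^0\preceq M\preceq(1+\sum_{i>n}g_i)M^0$. Hence $\|z\|_\infty$ is negligible and $\Phi\le2m$. Compute the first frame from $\ell^0$, and store a draw from $\mu^0$.

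### The path

Make the following moves in order.

1. Shrink $\theta$ by factors $e^{-h}$ until $4dR|\theta|\le h$.
2. Move to $\theta=e^{-jh}(\vartheta,0)$, where $j\ge0$ is the least integer giving $4dR|\theta|\le h$. Then enlarge $\theta$ in $j$ moves to $(\vartheta,0)$.
3. Shrink $\alpha$ until $\alpha\le L^{-5}/n$.

This takes $O(h^{-1}(L+\log\kappa))=\widetilde O(\sqrt n\log\kappa)$ steps.

The first and last states are *sampling states*. After a sampling state with parameter $\alpha$, the next one comes $\lceil\alpha^{-1/2}\rceil$ steps later, or at the end.

At a sampling state, call Proposition 7 successively $N+1$ times, with $N=\lceil CL/\eta^2\rceil$, starting from the stored point. Use the current frame, with the origin at the input point, so that only $B$ and $AB$ are needed. Set $\tilde\ell$ to the average of $\log s$ over the first $N$ outputs. Store the last output, and use it only as the input of the next call.

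Before every step, update the frame and compute $\tilde z$ by Lemma 13.

At the last state $W\le L^{-4}$, so Lemma 6 applies with $w'=0$ and $\mu'=\pi^P$. Draw up to $CL$ further samples. Accept each with probability
$$\mathbf 1_{t>dR}\,\min\Big\{1,\ \exp\Big(-2-\sum_iw_i(\log s_i-\tilde\ell_i)\Big)\Big\},$$
and output the $x$-coordinate of the first accepted point.

### Correctness

First consider an ideal run, in which each call returns a fresh exact sample. By (A) and Bernstein's inequality, each new $\tilde\ell$ has error at most $\eta/20$, except with negligible probability. By (9), between consecutive sampling states
$$\|\ell'-\ell\|_\infty+\|\sqrt{w'}-\sqrt w\|_2\le CL^{-7}.\tag{10}$$
So the error of $\tilde\ell$ stays below $\eta/10$. By induction, Lemmas 11–13 apply throughout.

In the final rejection step, consider the set $\{|F|\le1\}$ of Lemma 6. On this set the minimum above is at least $c$ and is proportional to $d\pi^P/d\mu$. Each trial therefore succeeds with constant probability, and the output is negligibly far from $\pi_\vartheta$.

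Now couple the real run to the ideal run, one call at a time. In the ideal run, the stored point does not influence the next sampling state or its frame. Conditionally on the states and frames so far, it has the law $\mu_{\rm old}$ of the preceding sampling state.

The tilt changes by at most one move between sampling states. So (10) and Lemma 6 give $\mu_{\rm old}\le C\mu_{\rm new}$ outside a set of negligible probability. Count an input in this set as a failure. The bounds of Proposition 7 then hold for the first call at each state, up to a constant factor. The other calls at that state have exactly stationary inputs. A union bound shows that the total failure probability is at most $\varepsilon/4$.

### Cost

The calls at a sampling state cost $\widetilde O(mn/\sqrt\alpha)$. Charge them to the next $\lceil\alpha^{-1/2}\rceil$ steps. The last two sampling states cost $\widetilde O(mn^{3/2})$. With Lemma 13, the expected work on runs without failure is at most $T_0=\widetilde O(mn^{3/2}\log\kappa)$.

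Abort and output $x_0$ after $2T_0/\varepsilon$ operations, or if an operation is undefined or no point is accepted. By Markov's inequality, the time limit adds at most $\varepsilon/2$ to the error. Failed runs add at most $T_0/2$ to the expected cost. ∎

## 7. The remaining proofs

**Proof of Corollary 2.** Let $x_0\sim\mu_0$ and $\Lambda=Cm\mathsf M/\varepsilon^2$. Let $\bar s_i$ be the mean slack under $\pi_\vartheta$. By (A) and Cauchy–Schwarz, all ratios $s_i(x_0)/\bar s_i$ lie in $[\Lambda^{-1},\Lambda]$ with probability at least $1-\varepsilon/4$.

On this event, adding the constraints $s_i\le\Lambda^2s_i(x_0)$ removes mass at most $m/\Lambda$. Choose coordinates in which $\sum_ia_ia_i^{\mathsf T}/s_i(x_0)^2=I$, at cost $O(md^{3/2})$. The truncated polytope admits $r=1$ and $R=\sqrt m\Lambda^2$.

Also $|a_i|\le s_i(x_0)\le\Lambda\bar s_i$. Letting $w\to0$ in (2) gives $|\vartheta|\le d\Lambda$. If this last inequality fails, output $x_0$. Otherwise apply Theorem 1 with error $\varepsilon/2$. Its parameter $\kappa$ is polynomial in $m\mathsf M/\varepsilon$. ∎

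**Proof of Corollary 3.** The normalizing constant of the initial state is explicit up to the factor $\mathbb E_{\mu^0}\varphi$, which is negligibly far from one.

The ratio of the normalizing constants at consecutive sampling states is the mean, under the earlier law, of the ratio of their unnormalized densities. By Lemma 6, this variable has relative variance $O(1)$. The same holds for the last ratio, whose numerator is
$$\int_{P\cap\{t>dR\}}e^{-\vartheta\cdot x}=dR\int_Ke^{-\vartheta\cdot x}.$$

There are $S=\widetilde O(\sqrt n\log\kappa)$ sampling states. At each, draw $CS/\varepsilon^2$ extra samples and use them only to estimate its ratio. In the ideal run, conditionally on the path of states, these estimates are independent and unbiased. For large $C$, their product has relative variance at most $\varepsilon^2/100$. Chebyshev's inequality and the coupling of Section 6 give the claim. The cost is multiplied by $O(S/\varepsilon^2)$. ∎

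**Proof of Proposition 4.** Let $\tau=1/(10p)$. Take the inequalities
$$|x_j|\le1,\qquad|x_j+t|\le1+2\tau\quad(j<d),\qquad|t|\le\tau .$$
They define the box $[-1,1]^{d-1}\times[-\tau,\tau]$. The metric is $g_0=\sum w_i^{1-2/p}a_ia_i^{\mathsf T}/s_i^2$, where the Lewis weights satisfy
$$w_i^{1/p}=\|a_i\|_{g_0^{-1}}/s_i\le1.$$
In particular $\|e_t\|_{g_0^{-1}}\le\tau$.

Suppose $|x_j|\le1/2$. Only four rows involve $x_j$, so their leverage scores $w_i$ sum to at least one. One of them has $w_i\ge1/4$, and hence $\|a_i\|_{g_0^{-1}}\ge1/3$.

Consider the other row with the same sign of $x_j$. Its normal differs by $\pm e_t$, and its slack differs by at most $3\tau$. Its weight is therefore at least
$$\frac14\Big(\frac{1-3\tau}{1+6\tau}\Big)^p\ge c.$$
These two rows contribute at least $c\,(v_j^2+(v_j+v_t)^2)\ge cv_t^2/2$ to $v^{\mathsf T}g_0v$.

Let $N$ count the indices with $|x_j|\le1/2$. We have shown that $(g_0^{-1})_{tt}\le C/(1+N)$. Under the uniform law $N$ is binomial with parameters $d-1$ and $1/2$, so $\mathbb E(g_0^{-1})_{tt}\le C/d$. The test function $t$ thus has Dirichlet form at most $C\varrho^2/d^2$ and variance $\tau^2/3$. ∎
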